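\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
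\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\GL}{\operatorname{GL}}

\title[The fourth moment on quaternionic Shimura varieties]{The Gaussian fourth moment of Hecke--Maass forms on quaternionic Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Hecke--Maass forms on compact quaternionic quotients of $\mathbb{H}^r$ have the fourth moment predicted by the random wave model, against every continuous test function. The quaternion algebra is assumed to ramify at some finite place. The result is unconditional, holds for every $r$, and is uniform in the relative sizes of the $r$ Laplace eigenvalues. For $r\ge 2$ the main point is that the mass of a form equidistributes along each single factor $\mathbb{H}$ whose eigenvalue is large, without any smoothing in the other variables. We also determine the limiting spectral distribution of the square of a form and evaluate some mixed moments. The proofs use a bound for the mass of Hecke eigenfunctions on small sets.
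\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Berry's random wave model \cite{Ber} predicts that a real eigenfunction with large eigenvalue and mean square one on a chaotic space has the moments $0,1,0,3,\dots$ of a standard Gaussian variable. On the modular surface, Hua--Huang--Li \cite{HHL} and Guo \cite{Guo} extended this prediction to products of several Hecke--Maass forms and Eisenstein series. They proved cases of type $(2,2)$ under the Generalized Riemann Hypothesis and the Generalized Ramanujan Conjecture.

The second moment is the subject of arithmetic quantum unique ergodicity (QUE), proved by Lindenstrauss \cite{Lin} and Soundararajan \cite{Sou}. For the fourth moment on the modular surface, Buttcane and Khan \cite{BK} obtained the Gaussian value under the Generalized Lindel\"of Hypothesis. Ki \cite{Ki} proved $\|\phi\|_4\ll t_\phi^{\varepsilon}$, where $t_\phi$ is the spectral parameter, and Zhu \cite{Zhu} has recently proved the asymptotic formula unconditionally. The last two proofs depend on the Fourier expansion at the cusp.

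Less is known on compact quotients. On quaternionic surfaces over $\mathbb{Q}$, Humphries and Khan \cite{HK} improved Sogge's bound $\|\phi\|_4\ll t_\phi^{1/8}$ \cite{Sog} to $t_\phi^{3/152+\varepsilon}$, and Hou and Huang \cite{HH} obtained power savings for all $L^q$-norms with $q>2$. On irreducible quotients of $\mathbb{H}^r$ with $r\geq 2$, we know of no earlier asymptotic formula for the fourth moment of individual forms, even a conditional one.

\subsection{The fourth moment on products of hyperbolic planes}
Let $F$ be a totally real field. Let $D$ be a quaternion algebra over $F$ that splits at exactly $r\ge1$ real places and ramifies at one or more finite places. Fix an Eichler order $\cO\subset D$, and let $\cO_+^\times$ be its group of units with totally positive reduced norm. The image $\Gamma$ of $\cO_+^\times$ in
\[
G=G_1\times\dots\times G_r=\PSL_2(\R)^r
\]
is an irreducible cocompact lattice. We give $X=\Gamma\backslash\mathbb{H}^r$ and $Y=\Gamma\backslash G$ their invariant probability measures.

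A \emph{Hecke--Maass form} is a real function $\phi$ on $X$, with $\|\phi\|_2=1$, that is an eigenfunction of the Hecke operators of \S\ref{ss:hecke} and of the partial Laplacians $\Delta_1,\dots,\Delta_r$. We denote the Laplace eigenvalues by $\lambda_j(\phi)=\frac14+t_j^2$ and their sum by $\lambda(\phi)$.

\begin{theorem}\label{thm:main}
For every $\psi\in C(X)$ we have
\[
\int_X\psi\,\phi^4\longrightarrow 3\int_X\psi
\]
as $\phi$ runs over Hecke--Maass forms with $\lambda(\phi)\to\infty$. In particular $\|\phi\|_4\ll_X1$.
\end{theorem}

\begin{remark}
The case $r\ge2$ has a difficulty that surfaces do not have. Take forms $\phi_1,\phi_2$ with large eigenvalues on two surfaces. Then $\phi_1(z_1)\phi_2(z_2)$ satisfies QUE on the product, and by the case $r=1$ its $L^4$-norm is bounded. However, its fourth moment tends to $9$. So the value $3$ cannot follow from QUE, upper bounds and local geometry alone. One must also show that a form on $X$ has no local correlation with any such product.
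\end{remark}

\subsection{Equidistribution along one factor}
The next theorem excludes this behaviour. Let $\{u_k\}_{k\ge0}$ be an orthonormal basis of $L^2(X)$ consisting of Hecke--Maass forms, with $u_0=1$.

\begin{theorem}\label{thm:spec}
Fix $1\le j\le r$ and a bounded continuous function $h$ on $[0,\infty)$. Then
\[
\sum_{k\ge1}|\langle\phi^2,u_k\rangle|^2\,h\Big(\frac{\lambda_j(u_k)}{\lambda_j(\phi)}\Big)\longrightarrow\frac2\pi\int_0^4\frac{h(x)}{\sqrt{x(4-x)}}\dd x
\]
as $\lambda_j(\phi)\to\infty$, uniformly in the other eigenvalues of $\phi$.
\end{theorem}

The limit measure has no atom at $0$. Hence, for test functions $\Psi$ that may vary with $\phi$,
\begin{equation}\label{eq:leaf}
\int_X(\phi^2-1)\Psi\longrightarrow0\qquad\text{if }\|\Psi\|_2\ll1\text{ and }\|\nabla_j\Psi\|_2=o(t_j).
\end{equation}
This strengthens QUE considerably, since $\Psi$ needs no regularity in the other $r-1$ variables.

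\subsection{Applications to mixed moments}
We obtain the following cases of the analogue on $X$ of the conjectures in \cite{HHL,Guo}.

\begin{corollary}\label{cor:mixed}
Let $f,g$ be Hecke--Maass forms with $\lambda(f),\lambda(g)\to\infty$, and let $\psi\in C(X)$.
\begin{enumerate}
\item We have $\int_X\psi f^2g\to0$. The case $f=g$ is allowed.
\item If $\lambda_j(f)/(1+\lambda_j(g))\to\infty$ for some $j$, then $\int_X\psi f^2g^2\to\int_X\psi$.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not evaluate the $(2,2)$ moment of two distinct forms whose eigenvalues are comparable at every place, nor any moment of degree above four. Non-compact quotients are not covered. The proofs use measure rigidity and give no rate of convergence.
\end{remark}

\subsection{Hecke eigenfunctions on small sets}
Fix a left invariant Riemannian metric on $\PSL_2(\R)$, and let $B_s$ be the ball of radius $s$ about the identity. For $\bs\in(0,1]^r$ put
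\[
B_\bs=B_{s_1}\times\dots\times B_{s_r},\qquad M=M(\bs)=(s_1\cdots s_r)^{-1}.
\]
Our main arithmetic tool is the following bound, which involves no Laplace eigenvalue.

\begin{theorem}\label{thm:small}
There is an absolute constant $0<\delta<1$ with the following property. If $v\in L^2(Y)$ is a Hecke eigenfunction with $\|v\|_2=1$, then for all $\bs$ and all Borel sets $E\subset Y$,
\[
\int_E|v|^2\ll M^{1/2-\delta}\,|EB_\bs|^{1/2}+M^{-1/2-\delta}.
\]
\end{theorem}

With $\delta=0$ this would give only a logarithmic bound for $\|\phi\|_4$. The asymptotic formulas need $\delta>0$.

\subsection{Ideas of proofs}
We decompose $\phi$ according to its direction of propagation in each factor. Pairs of nearby directions are controlled by the masses of tubes in $Y$. This is a multi-parameter form of the microlocal Kakeya--Nikodym method of Blair and Sogge \cite{BS}, which Hou and Huang \cite{HH} combined with amplification. We express it through relative traces of Sobolev norms, as in Bernstein and Reznikov \cite{BR}. Theorem \ref{thm:small} makes the contributions of all scales summable.

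To treat transversal directions, we form the microlocal lift (see \cite{Zel,Lin,SV}) in the first factor only. We regard it as a measure on $G_1$ with values in a Hilbert space, so that it records all oscillation in the other factors. By positivity and Lindenstrauss's theorem, this vector measure is dominated by Haar measure. Its density is fixed by the geodesic flow, and the spectral gap then forces it to be constant. This is the step that separates $3$ from $9$.

The proof of Theorem \ref{thm:small} starts from the amplifier of Iwaniec and Sarnak \cite{IS}. We use it through positivity as in Bourgain and Lindenstrauss \cite{BL}, and pass to operator norms on sets as in Brooks and Lindenstrauss \cite{BrL}. Estimating Hecke returns by $L$-functions follows an idea of Marshall \cite{Mar}. Together with a spacing property of quaternions of square norm, these tools give the theorem except when $|EB_\bs|$ is close to $M^{-1}$. In that range a large sieve leaves only a few automorphic representations that could carry mass on $E$. These have many large Hecke eigenvalues, so they can themselves be amplified efficiently.

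\subsection{Plan for this paper}
Section \ref{sec:2} collects the background. In \S\ref{sec:3} we prove the $L^4$ bounds, and in \S\ref{sec:4} we prove Theorems \ref{thm:main} and \ref{thm:spec} and Corollary \ref{cor:mixed}. These arguments assume Theorem \ref{thm:small}, which is proved in \S\ref{sec:5} using only \S\S\ref{ss:hecke}--\ref{ss:aut}.

\medskip
\textbf{Notation.} Implied constants may depend on $X$, on $\varepsilon>0$ and on fixed cutoff functions. We write $|E|$ for Haar measure and $\N$ for the absolute norm. The right regular representation is $R$, and $R(f)=\int f(b)R(b)\dd b$. The circle $\T=\R/2\pi\mathbb{Z}$ has measure one.

\section{Preliminaries}\label{sec:2}

\subsection{Hecke operators}\label{ss:hecke}
Call an integral ideal $\fn$ of $F$ \emph{admissible} if it has a totally positive generator and is prime to the discriminant of $\cO$. Let $\cO_+(\fn)$ be the set of $\gamma\in\cO$ for which $\nrd\gamma$ is such a generator. On functions on $Y$ define
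\[
T_\fn v(g)=(\N\fn)^{-1/2}\sum_{\gamma\in\cO_+^\times\backslash\cO_+(\fn)}v(\gamma g).
\]
Let $T_\fn^*$ be the same sum over primitive $\gamma$. These operators are self-adjoint, preserve nonnegativity and commute with $R$. For admissible primes,
\begin{equation}\label{eq:hecke}
\begin{aligned}
T_\fp^2&=T_{\fp^2}+1=T^*_{\fp^2}+1+\N\fp^{-1},\\
(T^*_{\fp^2})^2&=T^*_{\fp^4}+(1-\N\fp^{-1})T^*_{\fp^2}+1+\N\fp^{-1}.
\end{aligned}
\end{equation}
A \emph{Hecke eigenfunction} is a common eigenfunction of these $T_\fp$. A \emph{Hecke measure} is a countable convex combination of measures $|v|^2\dd g$, where each $v$ is a continuous Hecke eigenfunction of norm one.

\subsection{Automorphic representations}\label{ss:aut}
The space $Y$ is a connected component of the adelic quotient attached to $\cO$. By strong approximation, $T_\fn$ is the restriction of the adelic Hecke operator. We extend $\xi\in L^2(Y)$ by zero and write $\xi=\sum_\pi\xi_\pi$, where $\pi$ runs over automorphic representations of $D^\times(\mathbb{A}_F)$. Then $T_\fn\xi_\pi=\lambda_\pi(\fn)\xi_\pi$, and the restriction of $\xi_\pi$ to $Y$ is a Hecke eigenfunction.

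Only finitely many one-dimensional $\pi$ occur, and they satisfy $\|\xi_\pi\|_2\ll\|\xi\|_1$. We identify every other $\pi$ with its cuspidal Jacquet--Langlands transfer to $\GL_2$. Its analytic conductor is $C(\pi)\asymp\prod_{j\le r}(1+|\omega_j|)$, where the $\omega_j$ are its Casimir eigenvalues. We use three facts about these representations.

First, by Blomer and Brumley \cite{BB},
\begin{equation}\label{eq:ram}
|\lambda_\pi(\fp)|\le2(\N\fp)^{7/64}\le 2(\N\fp)^{1/9}.
\end{equation}
Their archimedean bound shows that $G_1$ has a spectral gap on the space $L^2_0(Y)$ of functions of mean zero. Thus there is $f_*\in C_c^\infty(G_1)$ with
\begin{equation}\label{eq:gap}
\int f_*=1,\qquad \|R(f_*)\|_{L^2_0(Y)}<1.
\end{equation}

Second, fix a nonnegative $\eta_0\in C_c^\infty(0,\infty)$ equal to $1$ on $[1,16]$. Detecting admissibility by narrow class group characters and applying the convexity bound gives
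\begin{equation}\label{eq:convex}
\sum_{\fn\text{ admissible}}\lambda_\pi(\fn)\,\eta_0(\N\fn/Z)\ll Z^{1/2}C(\pi)^{1/4+\varepsilon}.
\end{equation}

Third, the large sieve of Thorner and Zaman \cite[Theorem 1.1 and the first remark after it]{TZ} gives, for $Z\ge Q^{18}$,
\begin{equation}\label{eq:sieve}
\sum_{C(\Pi)\le Q}\Big|\sum_{\substack{\N\fn\le Z\\(\fn,\fq_\Pi)=1}}a(\fn)\lambda_\Pi(\fn)\Big|^2\ll Z^{1+\varepsilon}\sum_{\N\fn\le Z}|a(\fn)|^2 .
\end{equation}
Here $\Pi$ runs over cuspidal representations of $\GL_3(\mathbb{A}_F)$ with trivial central character, and $\fq_\Pi$ is the conductor. We apply this to the adjoint lifts $\Ad\pi$ of \cite{GJ}. At a finite place where $D$ ramifies, $\pi$ is a twist of the Steinberg representation. So $\pi$ is not dihedral and $\Ad\pi$ is cuspidal. We have $C(\Ad\pi)\ll C(\pi)$, and $\lambda_{\Ad\pi}(\fp)=\lambda_\pi(\fp)^2-1$ for admissible $\fp$. The lift determines $\pi$ up to a twist \cite[Theorem 4.1.2]{Ram}. Since the level is fixed, the map $\pi\mapsto\Ad\pi$ has fibres of bounded size.

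\subsection{Tubes and measure rigidity}
Let $a_\tau\in\PSL_2(\R)$ be the unit speed geodesic flow. Put
\[
\cT_s=B_s\cdot\{a_\tau:|\tau|\le1\},\qquad \cT_\bs=\cT_{s_1}\times\dots\times\cT_{s_r}.
\]
A product of boundedly many sets $\cT_\bs^{\pm1}$ has measure $\asymp M^{-2}$. The next two lemmas are consequences of Theorem \ref{thm:small}.

\begin{lemma}\label{lem:energy}
For every Hecke measure $\mu$,
\[
\mu(g\cT_\bs)\ll M^{-1/2},\qquad\int_Y\mu(g\cT_\bs)^2\dd g\ll M^{-3-\delta}.
\]
\end{lemma}

\begin{proof}
By Theorem \ref{thm:small}, a union of $n$ tubes $g\cT_\bs$ has $\mu$-measure $O(n^{1/2}M^{-1/2-\delta})$. The case $n=1$ gives the first bound.

Let $E_y=\{g:\mu(g\cT_\bs)>y\}$. Choose a maximal family $g_1,\dots,g_n\in E_y$ whose tubes are disjoint. Then $ny\ll n^{1/2}M^{-1/2-\delta}$, and the sets $g_k\cT_\bs\cT_\bs^{-1}$ cover $E_y$. Hence $|E_y|\ll y^{-2}M^{-3-2\delta}$. Integrate $2y|E_y|$ over $M^{-2}\le y\le1$; smaller $y$ contribute at most $M^{-4}$.
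\end{proof}

\begin{lemma}\label{lem:rigid}
If a weak limit $\mu$ of Hecke measures is invariant under $\{a_\tau\}\subset G_1$, then $\mu$ is Haar measure.
\end{lemma}

\begin{proof}
Lindenstrauss's theorem \cite[Theorem 1.1]{Lin} concerns a space $\Gamma'\backslash(\SL_2(\R)\times L)/K$, where $L$ is $S$-algebraic, $K\subset L$ is compact, and $\Gamma'$ is discrete with $\Gamma'\cap L$ finite. It states that an $a_\tau$-invariant probability measure is $\SL_2(\R)$-invariant if it is $L/K$-recurrent and its ergodic components have positive entropy.

The space $Y$ has this form with $L=\SL_2(\R)^{r-1}\times\PGL_2(F_\fp)$, for an admissible prime $\fp$ of degree one. Recurrence is proved in \cite[\S8]{Lin} from an inequality on the Hecke tree. That inequality is linear in $|v|^2$ and uniform in the eigenvalue, so it applies to Hecke measures.

Apply the first bound of Lemma \ref{lem:energy} with $\bs=(e^{-n},1,\dots,1)$. It shows that every Bowen ball of small radius for the times $[-n,n]$ has $\mu$-measure $O(e^{-n/2})$. So almost every ergodic component has positive entropy, as in \cite{BL}. Thus $\mu$ is $G_1$-invariant. Since $\Gamma$ projects densely to $G_2\times\dots\times G_r$, it is Haar measure.
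\end{proof}

\subsection{The circle model}\label{ss:circle}
It suffices to prove our results along a subsequence of any given sequence of forms. We may therefore assume that $t_j\to\infty$ for $j$ in a set $I$, and that the other eigenvalues stay bounded. We number the places so that $1\in I$, and so that $j=1$ in Theorem \ref{thm:spec}. All limits are taken along this sequence.

Let $\PSL_2(\R)$ act on the unit disc and on its boundary $\T$. Let $k_\alpha$ be the rotation by $\alpha$, and let $a_\tau$ move along the real diameter. The cocycle $p(b,\theta)=(b^{-1})'(\theta)$ is the Poisson kernel, and
\begin{equation}\label{eq:poisson}
p(k_\alpha a_\tau,\theta)=\frac{e^\tau}{1+\kappa(1-\cos(\theta-\alpha))},\qquad\kappa=e^\tau\sinh\tau.
\end{equation}
For $j\in I$ the group $G_j$ acts unitarily on $L^2(\T)$ by
\[
(b\cdot h)(\theta)=p(b,\theta)^{1/2+it_j}h(b^{-1}\theta).
\]
The generator $H_\beta$ of $k_\beta a_\tau k_{-\beta}$ acts as
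\begin{equation}\label{eq:lie}
(\tfrac12+it_j)\cos(\theta-\beta)+\sin(\theta-\beta)\,\partial_\theta.
\end{equation}

There is an isometry $h\mapsto\phi_h$ from $L^2(\T^I)$ to $L^2(Y)$ that sends the constant function $1$ to $\phi$ and satisfies $\phi_{b\cdot h}=R(b)\phi_h$. Each $\phi_h$ is a Hecke eigenfunction. For $V\in C^\infty(\T^I\times\T^I)$ we define $\phi[V]\in C^\infty(Y)$ by linearity and continuity from
\[
\phi[h\otimes h']=\phi_h\phi_{h'}.
\]
The group acts diagonally on $V$. Unless another place is specified, a function on $\T$ or $\T^2$ is regarded as a function of the variables at the place $1$.

\section{Upper bounds for the fourth moment}\label{sec:3}

\subsection{A local bilinear estimate}
Fix $j\in I$ and write $t=t_j$. A \emph{scale} is a power of $2$ in $[t^{-1/2},1]$. For a scale $s$, let $\cH_j(s)$ be the completion of the space of smooth functions supported in $|\theta|<10s$ (all of $\T$ if $10s>\pi$) for the norm
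\[
\big(\|h\|_2^2+(st)^{-2}\|h'\|_2^2\big)^{1/2}.
\]
Diagonalizing $-\partial_\theta^2$ shows that every orthonormal basis $\{e\}$ of $\cH_j(s)$ satisfies
\begin{equation}\label{eq:trace}
\sum_e\|e\|_2^2\asymp\sum_{n\ge1}\big(1+(n/s^2t)^2\big)^{-1}\asymp s^2t.
\end{equation}
We always choose bases consisting of smooth functions.

Call $V\in C^\infty(\T^2)$ a \emph{pair function of scale $s$} if the following conditions hold:
\begin{itemize}
\item $V$ is supported in $|\theta|,|\theta'|\le3s$;
\item its derivatives of order $n$ are $O_n(s^{-n})$;
\item unless $s$ is the smallest scale, $V$ vanishes for $|\theta-\theta'|<s/2$.
\end{itemize}

\begin{lemma}\label{lem:local}
There is a dyadic constant $0<\sigma_0<1/10$ with the following property. Let $V$ be a pair function of scale $s\le\sigma_0$, and let $\ell$ be a bounded functional on the Hilbert space $\cH_j(s)\otimes\cH_j(s)$. Then
\[
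\int_{1/2}^1\int_{-1}^1|\ell(k_{sx}a_\tau\cdot V)|^2\dd x\dd\tau\ll(st)^{-2}\|\ell\|^2.
\]
\end{lemma}

\begin{proof}
Put $(\theta,\theta')=(sy,sy')$ and $\Lambda=s^2t\ge1$. By \eqref{eq:poisson},
\[
k_{sx}a_\tau\cdot V=e^{2it\tau}e^{-i\Lambda\Phi}A,\qquad\Phi=\varphi(y-x)+\varphi(y'-x),
\]
where $\varphi(y)=s^{-2}\log(1+\kappa(1-\cos sy))$. The amplitude $A(x,\tau,y,y')$ has bounded derivatives and is supported in $|y|,|y'|<10$. The operators $(st)^{-1}\partial_\theta=\Lambda^{-1}\partial_y$ and $\Lambda^{-1}\partial_{y'}$ preserve this shape. By the Riesz representation theorem, $\ell(k_{sx}a_\tau\cdot V)$ is therefore a sum of four terms
\[
e^{2it\tau}s^2\iint e^{-i\Lambda\Phi}A_n\,\ell_n(y,y')\dd y\dd y',\qquad\|\ell_n\|_{L^2(\R^2)}\ll s^{-1}\|\ell\|,
\]
with amplitudes $A_n$ of the same kind.

It remains to show that these integral operators have norm $O(\Lambda^{-1})$ from $L^2(\dd y\dd y')$ to $L^2(\dd x\dd\tau)$. At the smallest scale this is trivial, as $\Lambda\asymp1$. At the other scales $|y-y'|\ge1/10$ on the support. The phase depends smoothly on $s\in[0,1]$, and at $s=0$ we have $\varphi(y)=\kappa y^2/2$. There the mixed Hessian in $(x,\kappa)$ and $(y,y')$ has determinant $\kappa(y-y')$. So the determinant is bounded away from zero for $s\le\sigma_0$, and H\"ormander's theorem on nondegenerate oscillatory integral operators \cite{Hor} gives the bound.
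\end{proof}

\begin{lemma}\label{lem:orth}
Let $Z_1,\dots,Z_n$ be strongly commuting self-adjoint operators, with $n\le r$. Let $F_\alpha$ be finitely many vectors in the domain of every product of the $Z_j$. Let $c_\alpha\in\R^n$ be points, $O(1)$ of which lie in any unit cube. Then
\[
\Big\|\sum_\alpha F_\alpha\Big\|^2\ll\sum_\alpha\Big\|\prod_j(i+Z_j-c_{\alpha,j})F_\alpha\Big\|^2.
\]
\end{lemma}

\begin{proof}
Realize each $Z_j$ as multiplication by a real function $z_j$. Apply Cauchy--Schwarz pointwise, using $\sum_\alpha\prod_j(1+(z_j-c_{\alpha,j})^2)^{-1}\ll1$.
\end{proof}

\subsection{Reduction to tubes}
Let $J\subset I$, let $\bs=(s_j)_{j\in J}$ be scales, and let $u\in C^\infty(\T^{I\setminus J})$. With $e$ running over an orthonormal basis of $\bigotimes_{j\in J}\cH_j(s_j)$, put
\[
\rho^u_\bs(g)=\prod_{j\in J}(s_j^2t_j)^{-1}\sum_e|\phi_{e\otimes u}(g)|^2.
\]
For almost every $g$, the sum over $e$ is the squared norm of the functional $h\mapsto\phi_{h\otimes u}(g)$. When $J=I$ we take $u=1$ and write $\rho_\bs$. We set $s_j=1$ for $j\notin J$, so that $M(\bs)$ and $\cT_\bs$ are defined.

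\begin{proposition}\label{prop:KN}
For $j\in J$, let $\sigma_j\le\sigma_0$ be a scale. Let $h_j$ be supported in an arc of length $\sigma_j$, with $h_j^{(n)}\ll_n\sigma_j^{-n}$, and put $h=\bigotimes h_j$. For any family $(u_\nu)$ in $C^\infty(\T^{I\setminus J})$,
\[
\Big\|\sum_\nu|\phi_{h\otimes u_\nu}|^2\Big\|_2\ll\sum_{\bs:\,s_j\le\sigma_j}\ \prod_{j\in J}(\sigma_js_j)^{1/2}\,\Big\|\sum_\nu\rho^{u_\nu}_\bs\Big\|_2 .
\]
The sums over $\nu$ may be replaced by integrals.
\end{proposition}

\begin{proof}
For $V$ on $\T^J\times\T^J$, let $F[V]=(\phi[V\otimes u_\nu\otimes u_{\nu'}])_{\nu,\nu'}$, regarded as an element of $L^2(Y;\ell^2)$. The left side of the proposition is $\|F[h\otimes h]\|$.

Take a dyadic partition of unity in $\theta-\theta'$, followed by a partition of unity in $\theta$. This gives
\[
h_j\otimes h_j=\sum_{s\le\sigma_j}\sum_\alpha k_\alpha\cdot V_{j,s,\alpha}.
\]
Here $\alpha$ runs over $O(\sigma_j/s)$ consecutive multiples of $s$, and each $V_{j,s,\alpha}$ is a pair function of scale $s$.

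Let $V$ be a tensor product of pair functions of scales $s_j$. Translating $V$ does not change $\|F[V]\|$. We average over the translations in Lemma \ref{lem:local} at every $j\in J$ and apply that lemma at each $g\in Y$. Norms of operators between Hilbert spaces multiply under tensor products, so
\begin{equation}\label{eq:piece}
\|F[V]\|^2\ll\prod_{j\in J}(s_jt_j)^{-2}\int_Y\Big(\sum_{\nu,e}|\phi_{e\otimes u_\nu}|^2\Big)^2=\prod_{j\in J}s_j^2\cdot\Big\|\sum_\nu\rho^{u_\nu}_\bs\Big\|_2^2.
\end{equation}

Now fix $\bs$ and sum over $\alpha=(\alpha_j)$. Choose $\beta_j$ at a right angle to the arc supporting $h_j$. We apply Lemma \ref{lem:orth} with
\[
Z_j=(is_jt_j)^{-1}R(H_{\beta_j}),\qquad c_{\alpha,j}=2s_j^{-1}\cos(\alpha_j-\beta_j).
\]
By \eqref{eq:lie} and $s_j^2t_j\ge1$, the operator $i+Z_j-c_{\alpha,j}$ sends $F[k_\alpha\cdot V]$ to $F[k_\alpha\cdot V']$, where $V'$ is again a tensor product of pair functions. So the squared norm of the sum over $\alpha$ is $O(\prod\sigma_j/s_j)$ times the right side of \eqref{eq:piece}. The triangle inequality in $\bs$ finishes the proof.
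\end{proof}

The constant function on $\T$ is a sum of $O(1)$ functions $h_j$ as above with $\sigma_j=\sigma_0$. Therefore
\begin{equation}\label{eq:KN}
\Big\|\sum_\nu|\phi_{1\otimes u_\nu}|^2\Big\|_2\ll\sum_\bs M(\bs)^{-1/2}\Big\|\sum_\nu\rho_\bs^{u_\nu}\Big\|_2.
\end{equation}

\begin{lemma}\label{lem:tube}
Let $\|u\|_2=1$, and let $\cT'$ be the product of the $\cT_{s_j}$ over all places $j$ outside $I\setminus J$. Then
\[
\rho^u_\bs(g)\ll\frac1{|\cT'|}\int_{\cT'}\varrho(gb)\dd b,
\]
where $\varrho$ is a convex combination of functions $|\phi_{e\otimes u}|^2$ with $e$ smooth and $\|e\|_2=1$.
\end{lemma}

\begin{proof}
Let $j\in J$ and $b\in\cT_{s_j}^{\pm1}$. Then $b$ moves the point $0\in\T$ by $O(s_j)$, and $\partial_\theta\log p(b,\theta)\ll s_j$ for $\theta\ll s_j$. So $b$ maps $\cH_j(s_j)$ boundedly into the space defined in the same way with a larger constant in place of $10$. Since $\phi_h(g)=\phi_{b^{-1}\cdot h}(gb)$, we get $\rho_\bs^u(g)\ll\widetilde\rho^{\,u}_\bs(gb)$ for $b\in\prod_{j\in J}\cT_{s_j}$, where the tilde refers to the larger spaces. By \eqref{eq:trace}, $\widetilde\rho^{\,u}_\bs$ is a bounded multiple of a function $\varrho$ of the stated form.

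At a place $j\notin I$, each $\phi_h$ is a Laplace eigenfunction with bounded eigenvalue. There we use the local mean value inequality.
\end{proof}

For $J=I$ the lemma gives $\rho_\bs(g)\ll M^2\mu(g\cT_\bs)$ with a Hecke measure $\mu$. By Lemma \ref{lem:energy},
\begin{equation}\label{eq:rho}
\|\rho_\bs\|_2\ll M(\bs)^{(1-\delta)/2}.
\end{equation}

\subsection{Consequences}
For the rest of \S\S\ref{sec:3}--\ref{sec:4} we write $t=t_1$. Let $m=\sum_e|\phi_e|^2$, where $e$ runs over an orthonormal basis of $\cH_1(1)$.

\begin{corollary}\label{cor:bounds}
\begin{enumerate}
\item There is an $n_0$ such that $\|\phi[V]\|_2\ll\|V\|_{C^{n_0}}$ for $V\in C^\infty(\T^2)$.
\item For fixed $\chi\in C_c^\infty(-1,1)$ and small dyadic $\sigma$,
\[
\limsup\big\|\phi[\chi((\theta-\theta')/\sigma)]\big\|_2^2\ll\sigma^\delta.
\]
\item We have $\|m\|_2\ll t$.
\end{enumerate}
\end{corollary}

\begin{proof}
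Apply Proposition \ref{prop:KN} with $J=I$ and $\sigma_1=\sigma$, splitting the constant function at the other places. Together with \eqref{eq:rho}, this gives
\begin{equation}\label{eq:bump}
\|\phi_{h_1}\|_4^4\ll\sigma^{1+\delta}
\end{equation}
for $h_1$ as in that proposition. Only finitely many derivatives of $h_1$ are used. Part (1) follows from a partition of unity, the Fourier expansion of $V$ and H\"older's inequality.

For (2), cut the function into $O(1/\sigma)$ pieces $V_\alpha$. Each is supported within $O(\sigma)$ of a point $(\alpha,\alpha)$ and has derivatives $O_n(\sigma^{-n})$. Expand $V_\alpha$ in a Fourier series on a square of side $O(\sigma)$. Then \eqref{eq:bump} and H\"older's inequality give $\|\phi[V_\alpha]\|_2^2\ll\sigma^{1+\delta}$. Divide the points $\alpha$ into $O(1)$ short arcs and apply Lemma \ref{lem:orth} on each, as in the proof of Proposition \ref{prop:KN}.

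For (3), use \eqref{eq:KN} with $J=I\setminus\{1\}$ and the family $(e)$. Here $\sum_e\rho^e_\bs=t\rho_{(1,\bs)}$, so \eqref{eq:rho} applies.
\end{proof}

\section{The proofs of Theorems \ref{thm:main} and \ref{thm:spec}}\label{sec:4}

\subsection{The microlocal lift in the first factor}
For $q$ in the Schwartz space $\cS(\T\times\R)$, put
\[
[q](\theta,\vartheta)=\sum_{n\in\mathbb{Z}}q\big(\theta,t(\vartheta-\theta+2\pi n)\big).
\]
Let $W(q)$ be the image of $[q]$ under the linear map $h\otimes\overline{h'}\mapsto\phi_h\overline{\phi_{h'}}$.

For almost every $g$ we can write $\phi_h(g)=\int(h\ell_0+t^{-1}h'\ell_1)$ with $\|\ell_0\|_2^2+\|\ell_1\|_2^2=m(g)$. Schur's test then gives
\begin{equation}\label{eq:W}
|W(q)|\ll\|q\|_\cS\,t^{-1}m,
\end{equation}
where $\|\cdot\|_\cS$ is a fixed Schwartz seminorm.

Fix a nonzero real $\omega\in C_c^\infty(-1,1)$, and let $w$ be the function $\omega(t^{1/2}\theta)$ normalized in $L^2(\T)$. Let $n_x$ be the unipotent group fixing $0\in\T$, parametrized so that $\partial_\theta\log p(n_x,0)=x$. In the coordinates $b=k_\alpha n_xa_\tau$, Haar measure on $G_1$ is $(2\pi)^{-1}\dd\alpha\dd x\dd\tau$.

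\begin{lemma}\label{lem:symbol}
Let $f\in C_c^\infty(G_1)$. Then $\int f(b)\,(b\cdot w)\otimes\overline{(b\cdot w)}\dd b=[q_t]$, where $q_t$ converges in $\cS(\T\times\R)$ to
\[
\widehat f(\theta,z)=\iint f(k_\theta n_xa_\tau)e^{-ixz}\dd x\dd\tau.
\]
\end{lemma}

\begin{proof}
Write $\vartheta=\theta+z/t$, $\alpha=\theta-y/\sqrt t$ and $c=n_xa_\tau$. The integral becomes
\[
q_t(\theta,z)=\iiint f(k_{\theta-y/\sqrt t}\,c)\,A_t(c,y)A_t(c,y+z/\sqrt t)\,e^{-iz\Theta}\dd y\dd x\dd\tau .
\]
Here $A_t(c,y)$ is a fixed multiple of $p(c,y/\sqrt t)^{1/2}\omega\big(\sqrt t\,c^{-1}(y/\sqrt t)\big)$, and $\int A_t(c,y)^2\dd y=1$. The function $\Theta$ is the mean of $\partial_\theta\log p(c,\cdot)$ between $y/\sqrt t$ and $y/\sqrt t+z/t$.

On the support, $c$, $y$ and $z/\sqrt t$ are bounded. In these variables $A_t$ has bounded derivatives, and $\Theta=x+O(t^{-1/2})$ with all derivatives. Repeated integration by parts in $x$ shows that $q_t$ is bounded in $\cS$. It converges pointwise to $\widehat f$, and hence in $\cS$.
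\end{proof}

The function $\widehat f$ does not change when $f$ is translated on the right by $a_\tau$. Let $e$ be a smooth unit vector in $L^2(\T^{I\setminus\{1\}})$. The bound \eqref{eq:W} also holds with $\phi_{h\otimes e}$ in place of $\phi_h$, and by \eqref{eq:trace} the corresponding function $m$ has integral $O(t)$. Therefore
\begin{equation}\label{eq:inv}
R(f)\big(R(a_\tau)-1\big)|\phi_{w\otimes e}|^2\longrightarrow0
\end{equation}
in $L^1(Y)$, uniformly in $e$. For $e=1$ the convergence also holds in $L^2(Y)$, by Corollary \ref{cor:bounds}(3). From \eqref{eq:inv} and Lemma \ref{lem:rigid} we obtain
\begin{equation}\label{eq:que}
\varrho\dd g\longrightarrow\dd g\quad\text{weakly}
\end{equation}
for every sequence $\varrho$ of convex combinations of functions $|\phi_{w\otimes e}|^2$.

\subsection{Equidistribution along the first factor}
The functions $W(q)$ may oscillate at frequency $t_j$ in each of the other variables. We now show that they nevertheless converge strongly.

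\begin{proposition}\label{prop:leaf}
For every $q\in\cS(\T\times\R)$, the function $W(q)$ converges in $L^2(Y)$ to the constant $\int_\T q(\theta,0)$.
\end{proposition}

\begin{proof}
The functions $\widehat f$ are dense in $\cS(\T\times\R)$. By \eqref{eq:W}, Corollary \ref{cor:bounds}(3) and Lemma \ref{lem:symbol}, it suffices to show that
\begin{equation}\label{eq:goal}
\big\|R(f)(|\phi_w|^2-1)\big\|_2\longrightarrow0\qquad(f\in C_c^\infty(G_1)).
\end{equation}

We first prove that, with a constant $C$ independent of $f$,
\begin{equation}\label{eq:dom}
\limsup\big\|R(f)|\phi_w|^2\big\|_2\le C\|f\|_1.
\end{equation}
We may assume $f\ge0$. Apply \eqref{eq:KN} with $J=I\setminus\{1\}$ and the family $f(b)^{1/2}\,b\cdot w$, $b\in G_1$. Together with Lemma \ref{lem:tube}, this gives
\[
\big\|R(f)|\phi_w|^2\big\|_2\ll\sum_\bs M(\bs)^{-1/2}\|F_\bs\|_2,\qquad F_\bs(g)=\frac1{|\cT'|}\int_{G_1}\int_{\cT'}f(b)\varrho_\bs(gbb')\dd b'\dd b.
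\]
The implied constant is independent of $f$, and $\varrho_\bs$ is as in \eqref{eq:que}. Covering the support of $f$ by translates of $\cT_1$ and using Lemma \ref{lem:energy}, we get $\|F_\bs\|_2\ll_fM(\bs)^{(1-\delta)/2}$. So the sum over $\bs$ has a summable majorant. For each fixed $\bs$, \eqref{eq:que} gives $\limsup\|F_\bs\|_\infty\le\|f\|_1$. Since $\sum_\bs M(\bs)^{-1/2}\ll1$, this proves \eqref{eq:dom}.

Fix any nonprincipal ultrafilter on our sequence, and let $\mathcal U$ be the corresponding Hilbert space ultrapower of $L^2_0(Y)$. The operators $R(b)$ and $R(f)$ act on $\mathcal U$ term by term. Let $\Xi(f)\in\mathcal U$ be the class of the sequence $R(f)(|\phi_w|^2-1)$. Then
\[
\|\Xi(f)\|\le C\|f\|_1,\qquad R(f')\Xi(f)=\Xi(f'*f),\qquad R(b)\Xi(f)=\Xi\big(f(b^{-1}\,\cdot\,)\big).
\]
So the closure $\mathcal U_0$ of the image of $\Xi$ is a continuous unitary representation of $G_1$. If $(f_n)$ is a nonnegative approximate identity, then $R(f_n)\to1$ strongly on $\mathcal U_0$.

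The vectors $\Xi(f_n)$ are bounded, so they have a weak cluster point $\zeta\in\mathcal U_0$. It satisfies $R(f)\zeta=\Xi(f)$ for all $f$. By \eqref{eq:inv} we have $R(f)(R(a_\tau)\zeta-\zeta)=0$ for all $f$, so $\zeta$ is fixed by every $a_\tau$. By Mautner's lemma it is fixed by $G_1$. Hence $\Xi(f)=(\int f)\zeta$. Now $\zeta=R(f_*)\zeta$, and \eqref{eq:gap} forces $\zeta=0$. The ultrafilter was arbitrary, so \eqref{eq:goal} follows.
\end{proof}

\subsection{The contribution of transversal directions}

\begin{proposition}\label{prop:trans}
Let $V\in C^\infty(\T^2)$ be symmetric and vanish near the set $\theta-\theta'\in\pi\mathbb{Z}$. For every $\psi\in C(Y)$,
\[
\int_Y\psi\,|\phi[V]|^2\longrightarrow2\|V\|_2^2\int_Y\psi.
\]
\end{proposition}

\begin{proof}
Let $V_+$ be the part of $V$ supported in $0<\theta-\theta'<\pi$. Then $\phi[V]=2\phi[V_+]$ and $\|V\|_2^2=2\|V_+\|_2^2$. For $x\in\R^2$ put $b_x=\exp(x_1H_0+x_2H_{\pi/2})\in G_1$. Let $\chi$ be a smooth probability density supported close to $0$. Since $\psi$ is uniformly continuous and $\|\phi[V_+]\|_2\ll1$, it suffices to prove that
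\begin{equation}\label{eq:avg}
\int\chi(x)\,\big|\phi[b_x\cdot V_+]\big|^2\dd x\longrightarrow\|V_+\|_2^2\quad\text{in }L^1(Y)
\end{equation}
whenever the support of $\chi$ is small enough.

For $q\in\cS(\T^2\times\R^2)$ define $[q]$ on $\T^2\times\T^2$ as before. Let $W_2(q)$ be its image under $U\otimes\overline{U'}\mapsto\phi[U]\overline{\phi[U']}$. Schur's test gives $|W_2(q)|\ll\|q\|_\cS\,t^{-2}m^2$, and so $\|W_2(q)\|_1\ll\|q\|_\cS$. Also $W_2(q_1\otimes q_2)=W(q_1)W(q_2)$, and such products span a dense subspace. Proposition \ref{prop:leaf} therefore gives
\begin{equation}\label{eq:W2}
W_2(q)\longrightarrow\int_{\T^2}q(\boldsymbol\theta,0)\quad\text{in }L^1(Y).
\end{equation}

Write $b_x\cdot V_+=e^{it\Phi(x,\boldsymbol\theta)}A(x,\boldsymbol\theta)$, with $\Phi$ and $A$ independent of $t$. The left side of \eqref{eq:avg} is the image of the kernel
\[
Q(\boldsymbol\theta,\boldsymbol\vartheta)=\int\chi(x)\,e^{it(\Phi(x,\boldsymbol\theta)-\Phi(x,\boldsymbol\vartheta))}A(x,\boldsymbol\theta)\overline{A(x,\boldsymbol\vartheta)}\dd x.
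\]
We have $\nabla_x\Phi(0,\boldsymbol\theta)=e^{i\theta}+e^{i\theta'}$. This maps the region $0<\theta-\theta'<\pi$ diffeomorphically onto a punctured disc. So if the support of $\chi$ is small, then
\[
|\nabla_x\Phi(x,\boldsymbol\theta)-\nabla_x\Phi(x,\boldsymbol\vartheta)|\gg\operatorname{dist}(\boldsymbol\theta,\boldsymbol\vartheta)
\]
on the support of the integrand. All higher $x$-derivatives of the phase difference are $O(\operatorname{dist}(\boldsymbol\theta,\boldsymbol\vartheta))$.

Choose $\chi_1\in C_c^\infty((-4,4)^2)$ whose $2\pi\mathbb{Z}^2$-translates sum to $1$. Then $Q=[q_t]$ with $q_t(\boldsymbol\theta,\mathbf z)=\chi_1(\mathbf z/t)Q(\boldsymbol\theta,\boldsymbol\theta+\mathbf z/t)$. Integration by parts in $x$ shows that $q_t$ is bounded in $\cS$. It converges pointwise, hence in $\cS$, and $\int q_t(\boldsymbol\theta,0)=\|V_+\|_2^2$. Now \eqref{eq:avg} follows from \eqref{eq:W2}.
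\end{proof}

\subsection{Proof of Theorem \ref{thm:spec}}
Let $\mathcal L=\Delta_1/\lambda_1(\phi)$, and let $\nu_\phi$ be the spectral measure of $\phi^2$ for $\mathcal L$. Put
\[
S=|e^{i\theta}+e^{i\theta'}|^2=2+2\cos(\theta-\theta').
\]
On functions on $X$ we have $\Delta_1=-R(H_0)^2-R(H_{\pi/2})^2$. By \eqref{eq:lie} and Corollary \ref{cor:bounds}(1),
\begin{equation}\label{eq:calc}
\big\|\chi(\mathcal L)\phi^2-\phi[\chi(S)]\big\|_2\longrightarrow0
\end{equation}
for every polynomial $\chi$. Taking $\chi(x)=(x/4)^n$ gives
\[
\limsup\int(x/4)^{2n}\dd\nu_\phi\ll(1+n)^{2n_0}.
\]
So, after passing to a subsequence, $\nu_\phi$ converges weakly and with all its moments to a finite measure $\nu$ on $[0,4]$. By polynomial approximation in $C^{n_0}[0,4]$, \eqref{eq:calc} then holds for every bounded smooth $\chi$.

For real $\chi\in C_c^\infty(0,4)$, Proposition \ref{prop:trans} gives $\int\chi^2\dd\nu=2\int_{\T^2}\chi(S)^2$. Next apply Corollary \ref{cor:bounds}(2) with an even cutoff equal to $1$ near $0$. The function appearing there is a smooth function of $S$ that equals $1$ near $S=4$. Letting $\sigma\to0$ gives $\nu(\{4\})=0$. Hence
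\[
\nu=\nu_0\delta_0+\frac{2\dd x}{\pi\sqrt{x(4-x)}}
\]
for some $\nu_0\ge0$. The second term has mass $2$ and first moment $4$.

To find $\nu_0$ we use the classical identity
\begin{equation}\label{eq:sumrule}
\langle\Delta_1\phi^2,\phi^2\rangle=4\int_X\phi^2|\nabla_1\phi|^2=\frac43\int_X\nabla_1(\phi^3)\cdot\nabla_1\phi=\frac43\lambda_1(\phi)\int_X\phi^4.
\end{equation}
In the limit it reads $4=\frac43(\nu_0+2)$, so $\nu_0=1$. The constant function $u_0$ contributes exactly $\delta_0$ to each $\nu_\phi$. Removing it gives the theorem. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Given $\varepsilon>0$, Theorem \ref{thm:spec} and \eqref{eq:calc} provide a real $\chi\in C_c^\infty(0,4)$ with
\[
\limsup\big\|\phi^2-1-\phi[\chi(S)]\big\|_2\le\varepsilon,\qquad\big|\,\|\chi(S)\|_2^2-1\big|\le\varepsilon.
\]
Apply Proposition \ref{prop:trans} and let $\varepsilon\to0$. This gives $\int\psi(\phi^2-1)^2\to2\int\psi$. Approximating $\psi$ by smooth functions in \eqref{eq:leaf} gives $\int\psi(\phi^2-1)\to0$. The theorem follows from
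\[
\phi^4=(\phi^2-1)^2+2(\phi^2-1)+1. \qed
\]

\subsection{Proof of Corollary \ref{cor:mixed}}
Since $L^4$-norms are bounded, we may assume that $\psi$ is smooth.

For (1), pass to a subsequence on which $\lambda_j(f)\to\infty$ for some $j$ and $y=\lambda_j(g)/\lambda_j(f)$ converges in $[0,\infty]$. With $\mathcal L=\Delta_j/\lambda_j(f)$ we have
\[
\|(\mathcal L-y)(\psi g)\|_2\ll(1+\sqrt y)\lambda_j(f)^{-1/2}.
\]
So the spectral measure of $\psi g$ concentrates at one point of $[0,\infty]$. The spectral measure of $f^2-1$ is tight and its limit has no atoms. Hence $\int\psi(f^2-1)g\to0$. Also $\int\psi g\to0$.

For (2), the identity \eqref{eq:sumrule} for $g$ gives $\|\nabla_j(\psi g^2)\|_2^2\ll1+\lambda_j(g)$. Apply \eqref{eq:leaf} first to $f$ with $\Psi=\psi g^2$, and then to $g$ with $\Psi=\psi$. \qed

\section{Hecke eigenfunctions on small sets}\label{sec:5}

It remains to prove Theorem \ref{thm:small}. We may assume that $M$ is large. Write $B=B_\bs$ and $\mathsf{v}=|EB|$. Since $B^3$ is covered by $O(1)$ right translates of $B$, we have $|EB^3|\ll\mathsf v$.

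For large $P$, let $\cP$ be the set of admissible primes with $P\le\N\fp\le2P$. Then $|\cP|\asymp P/\log P$. We write $\mathbb E$ for the average over $\cP$ and put
\[
\mathcal A=\mathbb E\,T_\fp,\qquad\mathcal B=\mathbb E\,T^*_{\fp^2}.
\]
For a Hecke eigenfunction $v$ with eigenvalues $\lambda_v(\fp)$, let $a(v)=\mathbb E|\lambda_v(\fp)|$. Then $a(v)|v|\le\mathcal A|v|$ pointwise. If $a(v)\le1/4$, then $|\lambda_v(\fp)|\le1/2$ for at least half of the primes, and \eqref{eq:hecke} gives
\begin{equation}\label{eq:B}
|v|\le3\,\mathcal B|v|.
\end{equation}

\subsection{Reduction to operator norms}
Let $\mathcal K=R(k)$, where $k$ is a smooth symmetric probability density supported in $B$. We choose it so that $k\ll M^3$ and each derivative in the $j$th factor costs $O(s_j^{-1})$.

A \emph{test function} is a function $\xi=\mathcal K\xi_0$, where $\xi_0\ge0$ is supported in $EB$ and $\|\xi_0\|_2=1$. It is nonnegative and supported in $EB^2$, and
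\begin{equation}\label{eq:test}
\|\xi\|_2\le1,\qquad\|\xi\|_1^2=\|\xi_0\|_1^2\le\mathsf v,\qquad\sum_\pi C(\pi)^{n}\|\xi_\pi\|_2^2\ll_nM^{2n}\quad(n\ge0).
\end{equation}
For even integers $n$ the last bound comes from applying Casimir operators to $k$. H\"older's inequality extends it to real $n$.

\begin{lemma}\label{lem:dual}
Let $\mathcal C$ be a positive multiple of $\mathcal A^2$ or of $\mathcal B$. If $\|v\|_2=1$ and $|v|\le\mathcal C|v|$, then
\[
\int_E|v|^2\ll\sup_\xi\|\mathcal C\xi\|_2^2,
\]
where $\xi$ runs over test functions.
\end{lemma}

\begin{proof}
Let $f_1(g)^2$ and $f_2(g)^2$ be the averages of $|v(gb)|^2$ over $b\in B$ and over $b\in B^2$ respectively. Then
\[
\int_E|v|^2\le\int_{EB}f_1^2,\qquad f_1\ll\mathcal Kf_2,\qquad\|f_2\|_2=1.
\]
Minkowski's inequality gives $f_1\le\mathcal Cf_1$. Hence, for every $\xi_0$ as above,
\[
\langle f_1,\xi_0\rangle\ll\langle\mathcal C\mathcal Kf_2,\xi_0\rangle\le\|\mathcal C\mathcal K\xi_0\|_2.\qedhere
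\]
\end{proof}

\subsection{Amplification by primes}

\begin{lemma}\label{lem:A}
Every Hecke eigenfunction $v$ with $a(v)>0$ satisfies
\[
\int_E|v|^2\ll a(v)^{-4}(MP)^\varepsilon\big(P^2\mathsf v+M^{1/2}P^{-2}\big)\|v\|_2^2.
\]
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:dual} with $\mathcal C=a(v)^{-2}\mathcal A^2$. Put $\mathcal D(Z)=\sum_\fn\eta_0(\N\fn/Z)T_\fn$, the sum running over admissible ideals. Expand $\mathcal A^4$ by the Hecke relations. For $\xi\ge0$, positivity gives
\[
\|\mathcal A^2\xi\|_2^2\ll P^\varepsilon\big(P^{-4}\langle\mathcal D(P^4)\xi,\xi\rangle+P^{-3}\langle\mathcal D(P^2)\xi,\xi\rangle+P^{-2}\|\xi\|_2^2\big).
\]
For a test function, \eqref{eq:convex} and \eqref{eq:test} give
\[
\langle\mathcal D(Z)\xi,\xi\rangle\ll Z^{3/2+\varepsilon}\mathsf v+Z^{1/2}M^{1/2+\varepsilon},
\]
where the first term comes from the one-dimensional representations.
\end{proof}

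\subsection{Amplification by squares}

\begin{lemma}\label{lem:B}
If $P\ge M^{1/2}$, then every test function satisfies
\[
\|\mathcal B\xi\|_2^2\ll P^\varepsilon\big(P^2\mathsf v+P^{-1}\big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:hecke},
\begin{equation}\label{eq:B2}
\|\mathcal B\xi\|_2^2\le\frac1{|\cP|^2}\sum_{\fp,\fq\in\cP}\langle T^*_{\fp^2\fq^2}\mathcal K^2\xi_0,\xi_0\rangle+\frac{\|\mathcal B\xi\|_2+2}{|\cP|}.
\end{equation}
Let $\Sigma\subset G$ be the set of images of the primitive elements of all the sets $\cO_+(\fp^2\fq^2)$. An element of $\Sigma$ determines $\fp\fq$. We claim that, uniformly in $g,g'\in G$,
\begin{equation}\label{eq:count}
\#(\Sigma\cap g'B^2g^{-1})\ll P^6M^{-3}.
\end{equation}
Granting this, the kernel of the first operator in \eqref{eq:B2} is
\[
\ll|\cP|^{-2}\cdot P^{-2}\cdot M^3\cdot P^6M^{-3}\ll P^{2+\varepsilon}.
\]
That term is thus $O(P^{2+\varepsilon}\mathsf v)$, and the lemma follows.

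To prove \eqref{eq:count}, let $c>0$ be small. Put $s_1'=cs_1M/P^2$, and $s_j'=cs_j$ for $j\ge2$. The set $B^2$ is covered by $O_c(P^6M^{-3})$ sets $bB_{\bs'}$. So it suffices to show that each set $g'bB_{\bs'}g^{-1}$ contains $O(1)$ points of $\Sigma$.

Represent each such point by $x=\gamma/l$, where $\gamma\in\cO$ and $l$ generates $\fp\fq$. We can choose $l$ so that $\nrd x$ lies in a fixed finite set of units. Sort the points by $\nrd x$ and by the sign of the normalized lift to $\SL_2(\R)$ at each split place. This gives $O(1)$ classes.

Suppose that $x=\gamma/l$ and $x'=\gamma'/l'$ are distinct points in one class, and put
\[
y=\nrd(1-x^{-1}x')=2-\operatorname{trd}(x^{-1}x').
\]
Since $D$ is a division algebra, $y\ne0$. Since $ll'y$ is integral, $|\N y|\ge(2P)^{-4}$. At the $j$th split place, $x^{-1}x'$ is conjugate to a matrix $1+O(s_j')$, so $y\ll s_j'^{\,2}$ there. At the other real places $|y|\le4$. Hence $|\N y|\ll c^{2r}P^{-4}$, which is a contradiction for small $c$.
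\end{proof}

Fix $0<\eta<1$ and take $P=M^{1/2+\eta}$. If $a(v)\ge1/4$ we use Lemma \ref{lem:A}. Otherwise we use \eqref{eq:B} with Lemmas \ref{lem:dual} and \ref{lem:B}. In both cases, for $\|v\|_2=1$,
\begin{equation}\label{eq:first}
\int_E|v|^2\ll M^\varepsilon\big(M^{1+2\eta}\mathsf v+M^{-1/2-\eta}\big).
\end{equation}

\subsection{The critical range}
The bound \eqref{eq:first} is trivial for $\mathsf v\ge M^{-1}$. The next proposition goes past this point.

\begin{proposition}\label{prop:crit}
Let $\delta_0=1/14400$. If $\mathsf v\le M^{-23/24}$, then every Hecke eigenfunction $v$ of norm one satisfies $\int_E|v|^2\ll M^{-\delta_0}$.
\end{proposition}

\begin{proof}
Take $P=M^{3/8}$. If $a(v)\ge1/4$, Lemma \ref{lem:A} gives the bound $M^{-5/24+\varepsilon}$. Otherwise, by \eqref{eq:B} and Lemma \ref{lem:dual}, it suffices to show that $\|\mathcal B\xi\|_2^2\ll M^{-\delta_0}$ for test functions $\xi$.

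The eigenvalue of $\mathcal B$ on $\pi$ is
\[
b_\pi=\mathbb E\big(\lambda_\pi(\fp)^2-1-\N\fp^{-1}\big)\ge-2.
\]
Since $\xi\ge0$, we have $\sum_\pi b_\pi\|\xi_\pi\|_2^2=\langle\mathcal B\xi,\xi\rangle\ge0$. So the negative eigenvalues are controlled by the positive ones, and
\begin{equation}\label{eq:pos}
\|\mathcal B\xi\|_2^2\le\sum_{b_\pi>0}(b_\pi^2+2b_\pi)\|\xi_\pi\|_2^2.
\end{equation}
Trivially $b_\pi\ll P$. By \eqref{eq:test}, the one-dimensional $\pi$ contribute $O(M^{-5/24})$, and those with $C(\pi)>M^3$ contribute $O(M^{-1})$. Those with $b_\pi\le M^{-\delta_0}$ contribute $O(M^{-\delta_0})$. Let $\mathcal F$ be the set of the remaining $\pi$.

We first show that $\mathcal F$ is small. For $\pi\in\mathcal F$ put $x_\fp=\lambda_{\Ad\pi}(\fp)$. Then $\sum_\cP x_\fp\gg P^{1-3\delta_0}$, whereas $(\sum_\cP x_\fp^2)^{1/2}\ll P^{13/18}$ by \eqref{eq:ram}. With $n=150$, Newton's identities therefore give
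\[
\Big(\sum_{\fp\in\cP}x_\fp\Big)^n\ll\Big|\sum_{\substack{\fp_1,\dots,\fp_n\in\cP\\\text{distinct}}}\lambda_{\Ad\pi}(\fp_1\cdots\fp_n)\Big|.
\]
We have $P^n>M^{56}$, so \eqref{eq:sieve} applies with $Q\asymp M^3$ and $Z=(2P)^n$. It gives $\sum_{\pi\in\mathcal F}b_\pi^{2n}\ll M^\varepsilon$. Hence
\begin{equation}\label{eq:few}
\sum_{\pi\in\mathcal F}(b_\pi^2+2b_\pi)\ll M^{2n\delta_0+\varepsilon}=M^{1/48+\varepsilon}.
\end{equation}

Next we amplify each $\pi\in\mathcal F$. Since $b_\pi>0$, we have $\mathbb E\lambda_\pi(\fp)^2>1$. Then \eqref{eq:ram} gives $\mathbb E|\lambda_\pi(\fp)|\gg P^{-1/9}=M^{-1/24}$. Apply Lemma \ref{lem:A} to the restriction of $\xi_\pi$ to $Y$, with $EB^2$ in place of $E$. We obtain
\[
\|\xi_\pi\|_2^4=|\langle\xi_\pi,\xi\rangle|^2\le\int_{EB^2}|\xi_\pi|^2\ll M^{1/6-5/24+\varepsilon}\|\xi_\pi\|_2^2.
\]
Thus $\|\xi_\pi\|_2^2\ll M^{-1/24+\varepsilon}$. By \eqref{eq:few}, the set $\mathcal F$ contributes $O(M^{-1/48+\varepsilon})$ to \eqref{eq:pos}.
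\end{proof}

\subsection{Proof of Theorem \ref{thm:small}}
Take $\eta=\delta_0/4$ and $\delta=\eta/2$, and put $U=M^{1/2-\eta}\mathsf v^{1/2}$.

If $\mathsf v\le M^{-1-6\eta}$, then $M^{1+2\eta}\mathsf v\le U$, and \eqref{eq:first} gives the theorem. If $M^{-1-6\eta}\le\mathsf v\le M^{-23/24}$, then $U\ge M^{-\delta_0}$, and Proposition \ref{prop:crit} gives it. If $\mathsf v\ge M^{-23/24}$, then $U\ge1$, and the bound is trivial. \qed

\end{document}
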